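\documentclass[12pt, a4paper, oneside]{amsart}
\usepackage{amsmath, amsthm, amssymb, geometry, hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\mv}{\rightsquigarrow}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

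\begin{document}

\title{Blowups of algebraically elliptic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the blowup of a smooth algebraically elliptic variety along any smooth center is algebraically elliptic.
More generally, ellipticity ascends along every proper surjective morphism of smooth varieties with retract rational generic fiber.
This settles the blowup half of Gromov's question on the birational invariance of ellipticity.
The main step is to show that sprays may be allowed to have indeterminacy of codimension two in each fiber.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

Gromov's Oka principle \cite{Gromov} is based on the notion of a dominating spray.
In the same paper, Gromov began the study of its algebraic version.

\begin{definition}
A smooth variety\footnote{Varieties are irreducible, separated and defined over $\bC$. They need not be complete or quasi-projective.} $X$ is \emph{elliptic} if there are a vector bundle $E\to X$ and a morphism $s:E\to X$, called a \emph{dominating spray}, such that for every $x\in X$ the restriction $s|_{E_x}$ sends $0_x$ to $x$ and is smooth at $0_x$.
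\end{definition}

Ellipticity is equivalent to subellipticity by a theorem of Kaliman and Zaidenberg \cite{KZ}.
Kusakabe \cite{Kusakabe} showed that every elliptic variety is the image of an affine space.
The known examples include smooth locally flexible varieties, smooth complete retract rational varieties \cite{Banecki,Kaliman}, and some irrational Fano varieties such as smooth cubic threefolds \cite{KZcubic} and very general quartic double solids \cite{DKZ}.

Gromov \cite[3.5.E$'''$]{Gromov} asked whether ellipticity is a birational invariant (see also \cite{LT19} and \cite[\S 4.2]{Zaidenberg}).
For smooth complete varieties, weak factorization splits the question into two halves, one about blowups along smooth centers and one about their inverses.
We answer the first half affirmatively, in a more general form.
A variety over a field $K$ is \emph{retract rational} if the identity of some dense open subset factors through an open subset of an affine space over $K$.

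\begin{theorem}
\label{theorem:main}
Let $\pi:Y\to X$ be a proper surjective morphism of smooth varieties whose generic fiber is retract rational over $\bC(X)$.
If $X$ is elliptic, then so is $Y$.
In particular, the blowup of an elliptic variety along any smooth center is elliptic.
\end{theorem}

Following a suggestion of Gromov, L\'arusson and Truong \cite{LT17} proved the last assertion for varieties that are locally complements of subsets of codimension at least two in an affine space.
Kaliman, Kutzschebauch and Truong \cite{KKT} extended it to locally stably flexible varieties, and Arzhantsev, Kaliman and Zaidenberg \cite{AKZ} treated complete uniformly rational varieties.
The case of Theorem \ref{theorem:main} where $X$ is a point is due to Banecki \cite{Banecki} and Kaliman \cite{Kaliman}.
For an arbitrary elliptic variety, Kusakabe \cite{Kusakabe20} proved that its blowups are Oka manifolds.
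Kusakabe and Miyazaki \cite{KM} recently showed that having a spray which dominates at \emph{some} point is a birational invariant of smooth projective varieties.
The analytic counterpart of Theorem \ref{theorem:main} fails even for projective manifolds, by the work of Wu and Zhou \cite[Corollary 1.4]{WZ}, who leave the algebraic case open.

We deduce Theorem \ref{theorem:main} from the following characterization of ellipticity.

\begin{theorem}
\label{theorem:removal}
A smooth variety $Y$ is elliptic if and only if it is covered by open subsets $U$ for which there are an open subset $W\subset U\times\bA^N$ containing $U\times\{0\}$ and a morphism $s:W\to Y$ such that for every $y\in U$
\begin{enumerate}
\item $s(y,0)=y$ and $s(y,\cdot)$ is smooth at $0$, and
\item the complement of the fiber $W_y$ in $\bA^N$ has codimension at least two.
\end{enumerate}
\end{theorem}

A general line through the origin is contained in a given fiber $W_y$.
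The difficulty is that this line may leave $W$ near infinity over points arbitrarily close to $y$.
Our proof removes these intersections by composing $s$ with itself many times.

Hironaka's elimination of indeterminacy and Theorem \ref{theorem:main} show that ellipticity is a birational invariant up to blowups.

\begin{corollary}
Let $X'$ be a smooth complete variety which is birational to a complete elliptic variety.
Then there is a composition $Y\to X'$ of blowups along smooth centers such that $Y$ and all of its smooth proper modifications are elliptic.
\end{corollary}

Restricting a spray to the preimage of an open subset, we get from Theorem \ref{theorem:removal} a result of Gromov--Winkelmann type (cf. \cite{FKZ} for flexible varieties).

\begin{corollary}
Let $s:E\to X$ be a dominating spray which is flat on every fiber $E_x$.
Then $X\setminus Z$ is elliptic for every closed subset $Z\subset X$ of codimension at least two.
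\end{corollary}

Finally, Kusakabe's results \cite[Theorem 1.2 and Corollary 1.5]{Kusakabe} now apply to all of these varieties.

\begin{corollary}
Let $\pi:Y\to X$ be as in Theorem \ref{theorem:main}, with $X$ elliptic.
Then some morphism $\bA^{\dim Y+1}\to Y$ maps its smooth locus onto $Y$.
Moreover, every morphism to $Y$ from a zero-dimensional subscheme of an affine variety extends to the whole variety.
\end{corollary}

\section{Partial sprays and paths}
\label{section:sprays}

We use the localization principle in the following form.

\begin{theorem}[{\cite[3.5.B]{Gromov}, \cite[Theorem 1.1]{KZ}}]
\label{theorem:localization}
A smooth variety $Y$ is elliptic if it is covered by open subsets $U$ with morphisms $s:U\times\bA^N\to Y$ satisfying condition \textup{(1)} of Theorem \ref{theorem:removal}.
\end{theorem}

Consequently, $Y$ is elliptic if, for the members $U$ of an open cover, the inclusion $U\hookrightarrow Y$ factors through an elliptic variety.

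In Sections \ref{section:sprays}--\ref{section:curves}, $Y$ is a smooth \emph{quasi-affine} variety.
Rings are Noetherian $\bC$-algebras, and points are scheme-theoretic points.

\begin{definition}
\begin{enumerate}[leftmargin=*]
\item A \emph{domain} over $Y$ is an open subset $W\subset Y\times\bA^M$ which contains $Y\times\{0\}$ and whose complement has codimension at least two.
\item A \emph{partial spray} is a domain $V\subset Y\times\bA^m$ with a morphism $s=s_V:V\to Y$ such that $s(y,0)=y$.
It is \emph{total} if $V=Y\times\bA^m$.
It \emph{dominates} at $y$ if $s(y,\cdot)$ is smooth at $0$.
We denote by $Y^\circ$ the open set of points at which some total spray dominates.
\item For a partial spray $V$ and an open subset $\Omega\subset Y\times\bA^M$, set
\[
V*\Omega=\{(y,\alpha,\beta):(y,\alpha)\in V,\ (s_V(y,\alpha),\beta)\in\Omega\}.
\]
\end{enumerate}
\end{definition}

If $W$ is a domain, then so is $V*W$.
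Indeed, $s_V$ is dominant, and the complement of $W$ has codimension at least one in every fiber and at least two in the general fiber.
If $W$ is a partial spray, then $V*W$ is the usual composed spray.
The operation $*$ is associative, and inserting zeros embeds $W$ in $V*W$, and both $V*W$ and $V'*W$ in $V*V'*W$.

For a ring $A$ and $f\in Y(A)$, let $\Omega_f(A)$ be the set of $\beta\in A^M$ such that $(f,\beta)$ maps $\Spec A$ into $\Omega$.
We keep the letter $f$ after base change.
A \emph{path} in $\Omega$ over $A$ is an element $\omega\in\Omega_f(A[t])$.
It is \emph{based} if $\omega(0)=0$.
For morphisms over $Y$, we omit the $Y$-coordinate of the values.

\begin{definition}
\label{definition:relations}
Let $W$ be a domain, $\Omega\subset Y\times\bA^M$ be open, $f\in Y(A)$ and $a\in A$.
\begin{enumerate}[leftmargin=*]
\item For $\beta,\beta'\in W_f(A)$, we write $\beta\sim\beta'$ if $(0,\beta)$ and $(0,\beta')$ are joined by a finite chain of paths in $V*W$ for some partial spray $V$.
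\item An element $\beta\in W_f(A)$ is \emph{$a$-accessible} if there are a partial spray $V$, a morphism $\Theta:Y\times\bA^\ell\times\bA^1\to V*W$ over $Y$ which vanishes on $Y\times\bA^\ell\times\{0\}$, and $\xi\in A^\ell$ such that $\Theta(f,\xi,a)=(0,\beta)$.
We say \emph{accessible} for $1$-accessible.
\item For $\beta,\beta'\in\Omega_f(A)$, we write $\beta\mv_a\beta'$ if there are a partial spray $V$, a morphism $\Theta:\Omega\times\bA^\ell\times\bA^1\to V*\Omega$ over $Y$ with $\Theta(y,w,\cdot,0)=(0,w)$ identically, and $\xi\in A^\ell$ such that $\Theta(f,\beta,\xi,a)=(0,\beta')$.
\end{enumerate}
\end{definition}

All three notions are preserved by base change, and $\sim$ is an equivalence relation.
The point of accessibility is that $\xi$ can be changed arbitrarily without leaving $V*W$.

\begin{lemma}
\label{lemma:rules}
\begin{enumerate}[leftmargin=*]
\item In Definition \ref{definition:relations} \textup{(3)}, it suffices to define $\Theta$ on $\Omega'\times\bA^1$, where $\Omega'\subset\Omega\times\bA^\ell$ is open and contains the image of $(f,\beta,\xi)$.
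\item The relation $\mv_a$ is transitive.
If $\beta$ is $a$-accessible and $\beta\mv_a\beta'$, then $\beta'$ is $a$-accessible.
In both notions, a multiple $ca$ may be replaced by $a$.
\item Let $A$ be integral, $0\neq\delta\in A$ and $\omega$ be a path in $\Omega$ over $A$.
If $\omega(t)\mv_u\omega(t+u)$ over $A[1/\delta][t,u]$, then $\omega(t)\mv_u\omega(t+\delta^nu)$ over $A[t,u]$ for $n\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is Gromov's rescaling argument.
By quasi-affineness, there are regular functions $q_i$ on $\Omega\times\bA^\ell$ vanishing outside $\Omega'$ and $c_i\in A$ with $\sum c_iq_i(f,\beta,\xi)=1$.
Add new coordinates $X_i$ with values $c_i$, and set $q=\sum X_iq_i$.
For $n\gg0$, the map $\Theta(\cdot,q^nu)$ is regular everywhere and equals $(0,w)$ on $\{q=0\}$.

(2) If the first morphism has value $(\alpha,w)$, apply the second one to $(s_V(y,\alpha),w)$ and retain $\alpha$.
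For the last assertion, include $c$ in $\xi$.

(3) Write $\xi=\xi'/\delta^l$ with $\xi'$ over $A[t,u]$, and use the morphism
\[
(y,w,\xi',\gamma,u)\mapsto\Theta(y,w,\xi'/\gamma^l,\gamma^nu).
\]
For $n\gg0$ it is regular and equals $(0,w)$ on $\{\gamma=0\}$.
\end{proof}

Fix a domain $W\subset Y\times\bA^M$.
Let $\cP$ be the affine space of polynomial maps $p:\bA^1\to\bA^M$ with $p(0)=0$ and degree at most a given number, which will always be the degree of the path under consideration.
A point of $Y\times\cP$ is \emph{stable} if $(y,p(t))\in W$ for all $t$ and all $(y,p)$ in a neighborhood of this point.
Let $\cJ\subset\cO(Y\times\cP)$ be the ideal of the closed set of nonstable points.

\begin{lemma}
\label{lemma:stable}
Let $K$ be a field and $\eta\in Y(K)$ lie over the generic point of $Y$.
\begin{enumerate}[leftmargin=*]
\item For general $v\in\bC^M$, the point $(\eta,p)$ is stable for every based path $p\in W_\eta(K[t])$ whose leading coefficient lies in $K^\times v$.
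\item Let $p\in K[t]^M$ and $q\in K[t]$ vanish at $0$, with $\deg q>\deg p$.
Assume that $p(t)\in W_\eta$ at all zeros of $q$.
Then $(\eta,p+qv)$ is stable for general $v\in\bC^M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a nonzero polynomial $F\in\cO(Y)[\beta]$ vanishing outside $W$, and $v$ at which its top degree form is nonzero.
Near $(\eta,p)$, the leading coefficient of $F(y,p(t))$ is invertible.
Hence the set $\{(y,p(t))\notin W\}$ is finite over a neighborhood of $(\eta,p)$.
Its image is closed and misses $(\eta,p)$.

(2) The set of $(t,v)$ with $q(t)\neq0$ and $p(t)+q(t)v\notin W_\eta$ has dimension at most $M-1$.
Thus $p+qv$ is a path in $W$ for general $v$, and (1) applies.
\end{proof}

From now on we fix a point $y_0\in Y$ and a partial spray $s_0:W_0\to Y$, $W_0\subset Y\times\bA^N$, which dominates at $y_0$ and whose complement has codimension at least two in \emph{every} fiber.
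For a complete local ring $(\Lambda,\fm)$, we call $f\in Y(\Lambda)$ \emph{centered} if it maps the closed point to $y_0$.
The morphism $W_0\to Y\times Y$, $(y,\beta)\mapsto(y,s_0(y,\beta))$, is smooth at $(y_0,0)$.
Hence, for centered $f$, any $g\in Y(\Lambda)$ and any ideal $\fj\subset\fm$,
\begin{equation}
\label{equation:small}
g\equiv f\bmod\fj\quad\Longrightarrow\quad g=s_0(f,r)\ \text{for some}\ r\in\fj^{\oplus N}.
\end{equation}
A polynomial in $\Lambda[\tau]$ is \emph{distinguished} if it is monic and reduces to a power of $\tau$ modulo $\fm$.

\begin{lemma}
\label{lemma:weierstrass}
Let $f\in Y(\Lambda)$ be centered, $k=\Lambda/\fm$ and $\eta$ be the generic point of $Y_k$.
Let $p\in\cP(\Lambda)$ have reduction $\bar p$ such that $(\eta,\bar p)$ is stable.
Set $g=s_0(f,\tau v)\in Y(\Lambda[[\tau]])$ with $v\in\bC^N$ general.
Then there is a distinguished polynomial $P$ such that $p(t)$ is an accessible element of $W_g(\Lambda[[\tau]][1/P][t])$.
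\end{lemma}

\begin{proof}
Take $\rho\in\cJ$ with $\rho(\eta,\bar p)\neq0$.
Since $s_0(y_0,\cdot)$ is dominant, $\rho(g,p)$ is nonzero modulo $\fm$.
By Weierstrass preparation, it is a unit times a distinguished polynomial $P$.
Now use the morphism
\begin{equation}
\label{equation:rho}
Y\times\cP\times\bA^1\to W,\qquad(y,p,a)\mapsto p(\rho(y,p)a)
\end{equation}
with $a=t/\rho(g,p)$.
\end{proof}

\section{Accessibility of paths}
\label{section:paths}

In this section we show that based paths over certain regular rings are accessible over $Y^\circ$.
We keep the domain $W$ and set
\[
\Omega=\{(y,p,t)\in Y\times\cP\times\bA^1:(y,p(t))\in W\}.
\]
The first lemma changes the coordinate $t$ by means of a detour in $Y$.

\begin{lemma}
\label{lemma:detour}
Let $B$ be a semilocal ring, $\bar B$ be its quotient by an ideal contained in the Jacobson radical, $f\in Y(B)$ and $\rho\in\cJ$.
Let $V$ be a partial spray and $\Theta_0:Y\times\bA^\ell\times\bA^1\to V$ be a morphism over $Y$ which vanishes on $Y\times\bA^\ell\times\{0\}$.
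Given $\xi(\tau)\in B[\tau]^\ell$, $p_\tau\in\cP(B[\tau])$ and $c(\tau)\in B[\tau]$, set
\[
g_\tau=s_V(f,\Theta_0(f,\xi(\tau),\tau)),\qquad Q(\tau)=c(\tau)\rho(g_\tau,p_\tau).
\]
Assume that $Q=PQ_1$ in $\bar B[\tau]$, where $P$ is monic, $P(0)=0$ and $(P,Q_1)=(1)$.
Let $\bar G\in\bar B[t]$ vanish on the set $\{P(\tau)=0,\ (g_\tau,p_\tau(t))\notin W\}\subset\Spec\bar B[\tau,t]$.

Then some power of $\bar G$ lifts to a polynomial $G\in B[t]$ with the following property.
If $t_0$ and $a$ are elements of a $B$-algebra such that $G(t_0)$ and $G(t_0+a)$ are units, then $(p_0,t_0)\mv_a(p_0,t_0+a)$ in $\Omega$.
\end{lemma}

\begin{proof}
Regard the coefficients of $\xi$, $c$ and $(p_\tau-p_0)/\tau$ as coordinates on an affine space $\bA^l$.
The data define a $B$-point of $Y\times\cP\times\bA^l$, which lies in an affine open subset $\Spec R$ because $B$ is semilocal.
We use the same letters for the universal data over $R$.
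By adding coordinates and localizing, we may lift finitely many elements of $\bar B$ to $R$, and invert finitely many elements of $R$ which become units in $\bar B$.

The closed set $Z=\{(g_\tau,p_\tau(t))\notin W\}\subset\Spec R[\tau,t]$ is contained in $\{Q=0\}$ and is disjoint from $\{t=0\}$.
So some polynomial $1+tH(\tau,t)$ vanishes on $Z$.
Write $Q=\sum q_i\tau^i$ and
\[
\frac{Q(\tau)-Q(\sigma)}{\tau-\sigma}=\sum_j\chi_j(\tau)\sigma^j,\qquad\chi_j=\sum_{i>j}q_i\tau^{i-j-1}.
\]
On $\{Q=0,\ \tau\neq0\}$ we have $\tau\chi_j=-\sum_{i\le j}q_i\tau^{i-j}\in R[\tau^{-1}]$.
Over $\bar B$, the displayed quotient is congruent modulo $P(\sigma)$ to $Q_1(\tau)(P(\tau)-P(\sigma))/(\tau-\sigma)$.
Comparing coefficients of $\sigma^j$ shows that the $\bar B$-span of the $\chi_j$ contains $\tau^iQ_1$ for all $i<\deg P$.
We may therefore choose an $R$-linear combination $\chi$ of the $\chi_j$ such that $\chi\equiv1\bmod P$ and $\chi\equiv0\bmod Q_1$ over $\bar B$.
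After dividing by $\chi(0)$, we have $\chi(0)=1$ in $R$.

Fix $n>\deg_\tau H$ and set $Z'=\{(\tau,t):(\tau,\chi(\tau)^nt)\in Z\}$.
On $Z'\cap\{\tau\neq0\}$,
\[
0=1+\chi^ntH(\tau,\chi^nt)\in1+\tau^{-1}R[t][\tau^{-1}].
\]
Thus $Z'$ is finite over $\Spec R[t]$ and has closed image.
Over $\bar B$, every point of $Z'$ satisfies $P=0$ and $\chi=1$, so $\bar G$ vanishes on this image.
Hence, after enlarging $R$, a power of $\bar G$ lifts to $G\in R[t]$ vanishing on $Z'$.
Since $Q$ is nonzero modulo each maximal ideal of $B$, we may also assume that $Q(\tau_0)$ is a unit of $R$ for some $\tau_0\in\bC$.

Introduce one more coordinate $\gamma$.
On the open set where $G(t)\neq0$, put
\[
\tau=\tau_0\left(1-(1-\gamma u)\frac{G(t+u)}{G(t)}\right),\qquad
\Theta=\bigl(\Theta_0(y,\xi(\tau),\tau),\ p_\tau,\ \chi(\tau)^n(t+u)\bigr).
\]
If $(\tau,t+u)$ were in $Z'$, we would have $G(t+u)=0$, hence $\tau=\tau_0$ and $Q(\tau)\neq0$, which is impossible.
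So $\Theta$ takes values in $V*\Omega$ for all $u$.
It equals $(0,p_0,t+u)$ whenever $\tau=0$, in particular for $u=0$.
Finally, write $G(t_0+a)=G(t_0)+ad$.
Then $\tau=0$ at $t=t_0$, $u=a$, $\gamma=d/G(t_0+a)$, and Lemma \ref{lemma:rules} (1) finishes the proof.
\end{proof}

\begin{lemma}
\label{lemma:semilocal}
Let $B$ be semilocal, $a\in B$, and let $f\in Y(B)$ have image in $Y^\circ$.
Then every $\beta\in W_f(B)\cap aB^M$ is $a$-accessible.
\end{lemma}

\begin{proof}
Let $\bar B=\prod k_i$ be the quotient by the Jacobson radical.
Write $\beta=a\beta_1$ and set $p(t)=t\beta_1+t(t-a)v_1$, so that $p(a)=\beta$.
Let $\eta_i$ be the generic point of $Y_{k_i}$.
Since $W$ is open, it contains $(\eta_i,\bar\beta)$.
By Lemma \ref{lemma:stable} (2), for general $v_1$ there is $\rho\in\cJ$ with $\rho(\eta_i,\bar p)\neq0$ for all $i$.

By composing sprays, take a total spray $s$ which dominates on the image of $f$.
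For a general constant vector $v$, the polynomial $\rho(s(f,\tau v),p)$ is nonzero in every $k_i[\tau]$.
Choose $c(\tau)$ so that its product with this polynomial has the same order $n\ge1$ at $\tau=0$ over every $k_i$.
We apply Lemma \ref{lemma:detour} with $\Theta_0=\tau v$, $p_\tau=p$ and $P=\tau^n$.
The set $\{(f,p(t))\notin W\}\subset\Spec\bar B[t]$ is finite and misses $t=0$ and $t=\bar a$.
So we can choose $\bar G$ with $\bar G(0)$ and $\bar G(\bar a)$ invertible, and we obtain $(p,0)\mv_a(p,a)$.
Restrict the resulting morphism to $t=0$ and compose it with the evaluation $\Omega\to W$, $(y,p,t)\mapsto(y,p(t))$.
\end{proof}

We also need a general position lemma for power series.

\begin{lemma}
\label{lemma:line}
Let $\Lambda_1=k[[z_1,\dots,z_n]]$, let $h,e\in\Lambda_1$ be nonzero and coprime, and let $\fp$ be a prime ideal with $e\notin\fp$.
Then there is $v\in\Lambda_1^n$ such that $\lambda h(z+\lambda v)$ is a unit times a distinguished polynomial $P_1\in\Lambda_1[\lambda]$, and $e(z+\lambda v)$ is invertible in $(\Lambda_1)_\fp[\lambda]/(P_1)$.
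\end{lemma}

\begin{proof}
Choose $v_0\in k^n$ with $h(\lambda v_0)\neq0$.
If $h$ or $e$ is a unit, take $v=v_0$.
Otherwise $\bar\Lambda=\Lambda_1/\fp$ is not a field.
With new variables $u=(u_1,\dots,u_n)$, consider
\[
\psi:\Lambda_1\to\bar\Lambda[[u,\lambda]],\qquad z\mapsto\bar z+\lambda(v_0+u).
\]
It is the composition of the flat homomorphism $\Lambda_1\to\bar\Lambda[[z',\lambda]]$, $z\mapsto\bar z+\lambda v_0+z'$, with the substitution $z'=\lambda u$.
The latter is flat after inverting $\lambda$, because its target is a completion of $\bar\Lambda[[z',\lambda]][u]/(z'-\lambda u)$.
By going down, and since $\psi(e)\notin(\lambda)$, no prime of height one contains both $\psi(h)$ and $\psi(e)$.

The ring $\bar\Lambda[[u,\lambda]]/(\psi(h))$ is finite free over $\bar\Lambda[[u]]$, and it follows that the norm of $\psi(e)$ is nonzero.
A nonzero power series over $\bar\Lambda$ does not vanish identically on $\fm_{\bar\Lambda}^{\oplus n}$.
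Lift a point where the norm is nonzero to $u\in\fm_{\Lambda_1}^{\oplus n}$, and take $v=v_0+u$.
\end{proof}

Call $(f,A)$ \emph{admissible} if it arises in the following way.
The ring $\Lambda$ is a complete local integral domain with coefficient field $k\supset\bC$, finite over a subring $\Lambda_1=k[[z_1,\dots,z_n]]$.
The morphism $f\in Y(\Lambda)$ is centered and dominant.
The ring $A$ is a localization of $\Lambda[1/e]$, where $0\neq e\in\Lambda_1$ and $\Lambda[1/e]$ is \'etale over $\Lambda_1$.

The next proof adapts Quillen's patching argument \cite{Quillen76}, and the finite correspondences used by Quillen \cite{Quillen73} and Ojanguren--Panin \cite{OP}.

\begin{proposition}
\label{proposition:accessible}
Let $(f,A)$ be admissible and $A'$ be an $A$-algebra with $f(\Spec A')\subset Y^\circ$.
Let $\omega$ be a based path in $W$ over $A$.
Then $\omega(t)$ is $t$-accessible over $A'[t]$, and $\omega(c)\mv_10$ over $A'$ for every unit $c\in A$.
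\end{proposition}

\begin{proof}
\emph{Step 1: Reductions.}
The path $\omega$ is defined over $\Lambda[1/e\delta]$ for some $\delta\in\Lambda$ which is invertible in $A$.
For $l\gg0$, the path $\omega(\delta^lt)$ has coefficients in $\delta\Lambda[1/e]$, and so is a path in $W$ over $\Lambda[1/e]$.
We may thus assume that $A=\Lambda[1/e]$.

Next we use a shear as in \cite{Gromov,Winkelmann}.
Let $I$ be the complement of $W$ and let $v\in\bC^M$ be general.
The projection along $v$ is finite on the generic fiber of $I\to Y$, and the line spanned by $v$ misses this fiber.
Hence some $w\in\cO(Y)[\beta]$ is invariant under translations along $v$, vanishes on $I$, and satisfies $w(\cdot,0)\neq0$.
The shears $\beta\mapsto\beta+a\,w(y,\beta)v$ preserve $W$.
For $l>\deg\omega$, the path $p=\omega+t^lw(f,\omega)v$ therefore satisfies $\omega\mv_tp\mv_t\omega$.
It suffices to treat $p$.
By Lemma \ref{lemma:stable} (1), there is $\rho\in\cJ$ with $\rho(f,p)\neq0$.

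We shall prove that
\begin{equation}
\label{equation:shift}
(p,t)\mv_u(p,t+u)\quad\text{in }\Omega\text{ over }A'[t,u].
\end{equation}
The first assertion follows from this by setting $t=0$ and evaluating.
For the second, set $t=c$ and $u=-c$, and note that the evaluation has the family of sections
\[
(y,\beta)\mapsto\bigl(y,\ p(t)+(\beta-p(c))t/c,\ c\bigr),\qquad(p,c)\in\cP\times(\bA^1\setminus\{0\}).
\]
Composing with these and using Lemma \ref{lemma:rules} (1) gives $p(c)\mv_10$.

By Lemma \ref{lemma:rules} (2), the elements $\delta\in A$ with $(p,t)\mv_u(p,t+\delta u)$ over $A[t,u]$ form an ideal $\fa$, and \eqref{equation:shift} holds if $\fa A'=A'$.
By Lemma \ref{lemma:rules} (3), it is enough to prove \eqref{equation:shift} with $A'$ replaced by $B=A_\fp$, for each prime $\fp$ lying over $Y^\circ$.

\emph{Step 2: A finite correspondence.}
Taking a norm, we find a nonzero $h\in\Lambda_1$ coprime to $e$ with $h=c_1\rho(f,p)$ for some $c_1\in A$.
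Apply Lemma \ref{lemma:line} to $h$, $e$ and $\fp\cap\Lambda_1$.
Set
\[
C=\Lambda[\lambda]/(P_1^2)\otimes_{\Lambda_1}\Lambda,
\]
where $\Lambda_1$ acts on the first factor through $z\mapsto z+\lambda v$.
We regard $C$ as a $\Lambda$-algebra through the first factor, and write $\Psi:\Lambda\to C$ for the map to the second factor.
Then $C$ is a complete local ring, finite over $\Lambda$.
Let $\fj$ be the kernel of the homomorphism $C\to\Lambda$ given by $\lambda\mapsto0$ and multiplication.
Since $\Psi f\equiv f\bmod\fj$, \eqref{equation:small} gives $r\in\fj^{\oplus N}$ with $\Psi f=s_0(f,r)$.

The element $\Psi(e)$ is invertible in $C_B=B\otimes_\Lambda C$.
Hence $\Psi$ extends to $A\to C_B$, and $C_B$ is finite \'etale over $B[\lambda]/(P_1^2)$.
So $C_B$ and $C_B/(P_1)$ are free over $B$, the first of twice the rank of the second.
The closed fiber of $C_B$ is a product of algebras $L[\varepsilon]/(\varepsilon^i)$ with $L$ a field.
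As the characteristic is zero, it is generated by one element.
By Nakayama's lemma, $C_B$ is generated over $B$ by one element $\tau$.
Subtracting an element of $B$, we arrange that $\fj C_B=(\tau)$.
Then $C_B/(P_1)=B[\tau]/(P)$ with $P$ monic and $P(0)=0$.
The elements $P$ and $P_1$ generate the same ideal of $C_B$, and comparing ranks gives
\[
C_B=B[\tau]/(P^2).
\]

\emph{Step 3: The detour.}
By Lemma \ref{lemma:semilocal}, $r\in(W_0)_f(C_B)$ is $\tau$-accessible.
Lifting its parameters to $\xi(\tau)\in B[\tau]^\ell$, we obtain $g_\tau$ as in Lemma \ref{lemma:detour} with $g_\tau\equiv\Psi f\bmod P^2$.
Lift $\Psi(p)$ and $\lambda\Psi(c_1)$ to polynomials $p_\tau$ and $c(\tau)$.
Then $p_0=p$, and the image of $Q=c(\tau)\rho(g_\tau,p_\tau)$ in $C_B$ is $\lambda\Psi(h)$, which generates $(P)$.
Thus $Q=PQ_1$ with $Q_1$ invertible modulo $P$.
On $\{P=0\}$ we have $(g_\tau,p_\tau(t))=\Psi(f,p(t))$, which lies in $W$ for all $t$.
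Lemma \ref{lemma:detour} with $\bar B=B$ and $\bar G=1$ now gives \eqref{equation:shift} over $B$.
\end{proof}

\begin{corollary}
\label{corollary:accessible}
Let $(f,A)$ be admissible with $f(\Spec A)\subset Y^\circ$.
Then every $\beta\in W_f(A)$ with $\beta\sim0$ is accessible.
\end{corollary}

\begin{proof}
We may replace $W$ by $V*W$ as often as we wish.
By Proposition \ref{proposition:accessible}, it suffices to merge a chain of paths starting at $0$ into one based path.
Suppose that a based path ends at $\beta_1$ and that $\omega$ is a path from $\beta_1$ to $\beta_2$.
The proposition gives $\Theta$ and $\xi$ realizing $\beta_1\mv_10$.
Then $\Theta(f,\omega(t),\xi,1-t)$ is a based path ending at $(0,\beta_2)$.
Conclude by induction on the length of the chain.
\end{proof}

\section{Realization of formal curves}
\label{section:curves}

Let $\Lambda$ be a complete local integral domain, $f\in Y(\Lambda)$ be centered and $A=\Sigma^{-1}\Lambda$ be a localization.
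Set $\hat A=\Sigma^{-1}(\Lambda[[\tau]])$.
For every distinguished polynomial $P$ we have $\hat A/(P)=A[\tau]/(P)$.

\begin{definition}
A \emph{formal curve} at $f$ is a pair $(g,P)$, where $g\in Y(\Lambda[[\tau]])$ satisfies $g|_{\tau=0}=f$ and $P\in\Lambda[\tau]$ is distinguished.
It is \emph{realizable} over $A$ if for every $n$ there are a partial spray $V$ and a based path $\varphi\in V_f(A[\tau])$ with $s_V(f,\varphi)\equiv g\bmod\tau P^n$.
\end{definition}

Our aim is Proposition \ref{proposition:realizable}, which realizes all formal curves off a smooth divisor.
We first explain how realizability is used.

\begin{lemma}
\label{lemma:patching}
Let $(g,P)$ be realizable over $A$ and $W\subset Y\times\bA^M$ be a domain.
Let $\gamma(\tau,t)\in\hat A[t]^M$ define an accessible element of $W_g(\hat A[1/P][t])$.
Then there are a partial spray $V$ and a vector $\Phi(\tau,t)$ of polynomials over $A$ such that
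\begin{enumerate}
\item $\Phi(0,t)=(0,\gamma(0,t))$,
\item $\Phi(1,t)$ is independent of $t$ and is the end of a based path in $V*W$, and
\item $(f,\Phi)$ maps every point of $\Spec A[\tau,t]$ into $V*W$, except for the points of $\{P=0\}$ at which $(g,\gamma)\notin W$.
\end{enumerate}
In particular, if $\gamma\in W_g(\hat A)$ is independent of $t$, then $\gamma|_{\tau=0}\sim0$ over $A$.
\end{lemma}

\begin{proof}
Write $(0,\gamma)=\Theta(g,\xi/P^l,1)$ with $\xi$ over $\hat A[t]$.
The coordinates of $\Theta$ are polynomials over $\cO(Y)$, say of degree at most $D$.
Take $n=lD+1$ and a based path $\varphi$ in a partial spray $V_1$ such that $g'=s_{V_1}(f,\varphi)\equiv g\bmod\tau P^n$.
Choose $\xi'$ over $A[\tau,t]$ with $\xi'\equiv\xi\bmod\tau P^n$.
Since $P(1)$ is a unit, we can set
\[
a=1-\tau P(\tau)^n/P(1)^n,\qquad\Phi=\bigl(\varphi,\ \Theta(g',\xi'/P^l,a)\bigr).
\]
The vector $P^{lD}\Theta(g',\xi'/P^l,a)$ is polynomial and is congruent to $P^{lD}(0,\gamma)$ modulo $\tau P^n$.
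Hence $\Phi$ is polynomial and $\Phi\equiv(\varphi,0,\gamma)\bmod\tau P$.
This proves (1), and (3) along $\{P=0\}$.
Off $\{P=0\}$, (3) holds by the definition of $\Theta$.
Finally, $\Phi(1,t)=(\varphi(1),0,0)$.
\end{proof}

\begin{lemma}
\label{lemma:congruent}
Let $0\neq z\in\fm$, and assume that every formal curve at $f$ is realizable over $A[1/z]$.
Let $W\subset Y\times\bA^M$ be a domain and $\beta,\beta'\in\fm^{\oplus M}$ be congruent modulo $z\Lambda$.
Then $\beta\sim\beta'$ over $A$.
\end{lemma}

\begin{proof}
Set $c=((\beta'-\beta)/z-\beta)/(1+z)$ and
\[
p(t)=t\beta+t(t-1)c+t(t-1)(t-1-z)v_1
\]
with $v_1\in\bC^M$ general.
Then $p(1)=\beta$ and $p(1+z)=\beta'$.
Lemmas \ref{lemma:stable} (2) and \ref{lemma:weierstrass} give a formal curve $(g,P)$ for which Lemma \ref{lemma:patching} applies to $\gamma=p(t)$ over $A[1/z]$.
Let $\Phi$ be the result.

The set $\{P=0,\ (g,p(t))\notin W\}$ is finite over $\Spec\Lambda[t]$.
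Its image misses the point $(\fm,t-1)$, because $\beta\equiv0\bmod\fm$.
So some $G\in\Lambda[t]$ with $G(1)$ invertible vanishes on it.
Put
\[
\tilde G(u)=G(1+zu)\left(\frac{1-u}{G(1)}+\frac{u}{G(1+z)}\right),\qquad\tau(u)=(1-\tilde G(u))^n.
\]
Then $\tau(u)\in z^n\Lambda[u]$ and $\tau(0)=\tau(1)=0$.
For $n\gg0$, the vector $\omega(u)=\Phi(\tau(u),1+zu)$ has coefficients in $A$ and is congruent to $(0,\beta)$ modulo $z$.
So it lies in $V*W$ along $\{z=0\}$.
It also does so off $\{z=0\}$, since $G(1+zu)=0$ forces $\tau(u)=1$, where $P$ does not vanish.
Thus $\omega$ is a path from $(0,\beta)$ to $(0,\beta')$.
\end{proof}

\begin{proposition}
\label{proposition:realizable}
Let $\Lambda=k[[x_1,\dots,x_n]]$ with $n\ge1$, and let $f\in Y(\Lambda)$ be centered.
Assume that $f$ maps the punctured spectrum into $Y^\circ$ and that its restriction to the axis $\{x_2=\dots=x_n=0\}$ is dominant.
Then every formal curve at $f$ is realizable over $\Lambda[1/x_n]$.
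\end{proposition}

\begin{proof}
Let $b=(b_1,\dots,b_N)$ be new variables, regarded as an element of $(W_0)_f(\Lambda[[b]])$.
We use the following observation.
\begin{itemize}
\item[$(*)$] Let $\Lambda'$ be a complete local integral domain with a centered morphism $f$, and let $\Sigma\subset\Lambda'\setminus\{0\}$ be multiplicative.
If $b$ is accessible over $\Sigma^{-1}(\Lambda'[[b]])$, then for $\Lambda''=\Lambda'$ or $\Lambda'[[b]]$, every formal curve at $f\in Y(\Lambda'')$ is realizable over $\Sigma^{-1}\Lambda''$.
\end{itemize}
Indeed, write $g=s_0(f,r)$ with $r\equiv0\bmod\tau$, using \eqref{equation:small}.
The substitution $b\mapsto r$ gives $(0,r)=\Theta(f,\xi,1)$ over $\Sigma^{-1}\Lambda''[\tau]/(\tau P^l)$ for any $l$.
Lifting $\xi$ to a vector of polynomials gives the required based path $\varphi=\Theta(f,\xi(\tau),1)$.

For $0\le m\le n-1$, consider the complete local integral domains $T$ with a finite homomorphism $k[[x_{m+1},\dots,x_n]]\to T$ which does not kill $x_n$.
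Set
\[
\Lambda_T=T[[x_1,\dots,x_m,b]],\qquad A_T=\Lambda_T\otimes_T\Frac T.
\]
These are $\Lambda$-algebras, and $\Spec A_T$ maps into $Y^\circ$.
If $m\ge1$, then $f$ is dominant over $\Lambda_T$ by the assumption on the axis.
Cohen's structure theorem for $T$ then shows that $(f,A_T)$ is admissible, as are its localizations.
We prove the following by induction on $m$, making linear changes of $x_2,\dots,x_{n-1}$ along the way.
\begin{itemize}
\item[$(\mathrm{C}_m)$] For every such $T$, we have $b\sim0$ over $A_T$.
\end{itemize}
For $m=n-1$ and $T=k[[x_n]]$, the pair $(f,A_T)=(f,\Lambda[[b]][1/x_n])$ is admissible, also when $n=1$.
So $(\mathrm{C}_{n-1})$, Corollary \ref{corollary:accessible} and $(*)$ imply the proposition.

\emph{Step 1: Proof of $(\mathrm{C}_0)$.}
Apply Lemma \ref{lemma:weierstrass} over $T[[b]]$ to $p(t)=tb+t(t-1)v_1$ with $v_1$ general.
For general $v$ we get a formal curve $(g,P)$ with $g=s_0(f,\tau v)$, such that $b=p(1)$ is accessible over $g$ after inverting $P$.
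The complement of $W_0$ has codimension at least two in every fiber, so the line $\tau v$ lies in $W_0$ over the image of the generic point of $\Spec T$.
By constructibility, it is a path over $T[1/e]$ for some nonzero $e\in T$ \emph{which is the pullback of a function on $Y$}.
This path realizes $(g,P)$, and Lemma \ref{lemma:patching} gives $b\sim0$ over $T[[b]][1/e]$.

\emph{Step 2: A second induction.}
Let $m\ge1$ and assume $(\mathrm{C}_{m-1})$.
Applied to $k[[x_m,\dots,x_n]]$, it gives a nonzero element $e$ of this ring with $b\sim0$ over $\Lambda[[b]][1/e]$.
We may assume that $e$ is the product of a unit, a power of $x_n$ and a distinguished polynomial in $x_m$.
For $m=1$ this holds because $e$ comes from $Y$ by Step 1 and hence is nonzero on the axis.
For $m\ge2$ it holds after a linear change of $x_m,\dots,x_{n-1}$, which does not affect $(\mathrm{C}_{m-1})$.
It now suffices to prove the following, for all $T$ as in $(\mathrm{C}_m)$.
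\begin{itemize}
\item[$(**)$] If $E\in T[x_m]$ is distinguished and $b\sim0$ over $A_T[1/E]$, then $b\sim0$ over $A_T$.
\end{itemize}
We argue by induction on $\deg E$, the case $\deg E=0$ being trivial.

\emph{Step 3: Adjoining a root.}
Let $\kappa=\Frac T$, let $\theta$ be a root of $E$ in an algebraic closure of $\kappa$, and set $T'=T[\theta]$.
Write $E=zE'$ with $z=x_m-\theta$.
We show that $b\sim0$ over $A_{T'}$.
By the induction on the degree, it suffices to do so over $A=A_{T'}[1/E']$.

Let $f'\in Y(\Lambda_{T'})$ be obtained from $f$ by substituting $\theta$ for $x_m$.
Then $f'\equiv f\bmod z$, so $f'=s_0(f,r)$ with $r\equiv0\bmod z$.
By the hypothesis of $(**)$, Corollary \ref{corollary:accessible} and $(*)$, all formal curves at $f\in Y(\Lambda_{T'})$ are realizable over $A[1/z]$.
Lemma \ref{lemma:congruent} for the domain $W_0*W_0$ therefore gives
\[
(0,b)\sim(r,b)\quad\text{and}\quad(r,0)\sim(0,0)\quad\text{over }A.
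\]
Now regard $T'$ as a finite $k[[x_m,\dots,x_n]]$-algebra through $x_m\mapsto\theta$.
Then $(\mathrm{C}_{m-1})$ shows that $b\sim0$ in $(W_0)_{f'}(A)$.
Keeping the first coordinate $r$ fixed along these paths, we join $(r,0,b)$ to $(r,0,0)$ in a domain $W_0*V*W_0$.
After inserting zeros, the three chains lie in a single domain $V'*W_0*V*W_0$.
Together they show that $b\sim0$ over $A$.

\emph{Step 4: Descent to $T$.}
Let $\Psi:\Lambda_T\to\Lambda_T[[\tau]]$ be the substitution $x_m\mapsto x_m+\tau$.
Set $g=\Psi f$ and $P=E(x_m+\tau)$.
We claim that $(g,P)$ is realizable over $A_T$.

Fix $l$, and factor $E^l=\prod_iE_i^{l_i}$ with distinct monic irreducible polynomials $E_i$ over $\kappa$.
The polynomials $P_i=E_i(x_m+\tau)^{l_i}$ are pairwise comaximal in $A_T[\tau]$.
Let $\theta_i$ be a root of $E_i$ and $T_i=T[\theta_i]$.
By Step 3, Corollary \ref{corollary:accessible} and $(*)$, some based path $\varphi_i$ over $A_{T_i}$ realizes $g$ modulo $\tau P^l$.
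By Proposition \ref{proposition:accessible},
\[
(0,\varphi_i(\tau))=\Theta_i(f,\xi_i(\tau),\tau),
\]
where $\Theta_i$ takes values in a partial spray $V_i$ and vanishes when its last argument does.
Since $E_i$ is separable, Hensel's lemma gives a $\kappa$-algebra homomorphism $\kappa(\theta_i)\to\kappa[X]/(E_i^{l_i})$.
Putting $X=x_m+\tau$, we obtain a homomorphism of $A_T[\tau]$-algebras
\[
A_{T_i}[\tau]=A_T[\tau]\otimes_\kappa\kappa(\theta_i)\longrightarrow A_T[\tau]/(P_i).
\]
Lift the image of $\xi_i$ to a vector $\xi_i'$ over $A_T[\tau]$.
Then $s_{V_i}(f,\Theta_i(f,\xi_i',\tau))\equiv g\bmod P_i$.

Choose $\varepsilon_i\in A_T[\tau]$ congruent to $1$ modulo $P_i$ and to $0$ modulo the other $P_j$.
Starting from $g_0=f$, define
\[
\alpha_i=\Theta_i(g_{i-1},\xi_i',\tau\varepsilon_i),\qquad g_i=s_{V_i}(g_{i-1},\alpha_i).
\]
Then $(\alpha_1,\alpha_2,\dots)$ is a based path in $V_1*V_2*\cdots$ over $A_T$, whose image in $Y$ agrees with $g$ modulo $P^l$ and modulo $\tau$.
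Since $P(0)=E$ is not a zero divisor, it agrees with $g$ modulo $\tau P^l$.
This proves the claim.

By Corollary \ref{corollary:accessible}, $b$ is accessible over $A_T[1/E]$.
Applying $\Psi$, we see that $\gamma=b$ is accessible over $g$ after inverting $P$.
Lemma \ref{lemma:patching} yields $b\sim0$ over $A_T$, which proves $(**)$.
\end{proof}

\section{Proof of Theorem \ref{theorem:removal}}
\label{section:removal}

After a reduction to the quasi-affine case, we construct a spray over a complete local ring, one variable at a time.
We then descend it to the Zariski local ring.

\begin{proof}[Proof of Theorem \ref{theorem:removal}]
Only the sufficiency of the condition needs proof.

\emph{Step 1: Reduction to the quasi-affine case.}
Cover $Y$ by finitely many affine open sets $Y\setminus D_i$, where the $D_i$ are effective Cartier divisors.
Let $\widetilde Y\to Y$ be the fiber product of the complements of the zero sections in the bundles $\cO(-D_i)^{\oplus2}$.
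The inclusions $\cO(-D_i)\to\cO$ define regular functions on $\widetilde Y$ whose nonvanishing loci are quasi-affine and cover $\widetilde Y$.
So $\widetilde Y$ is quasi-affine.

Let $s:W\to Y$ be as in the theorem, with $U$ so small that all $\cO(-D_i)$ are trivial on it.
Since $\mathrm{Pic}\,W=\mathrm{Pic}\,U$, these trivializations extend from $U\times\{0\}$ to trivializations of the bundles $s^*\cO(-D_i)$.
In these terms, the map
\[
((y,\zeta),(\beta,\zeta'))\mapsto(s(y,\beta),\zeta+\zeta')
\]
shows that $\widetilde Y$ satisfies the condition of the theorem.
As $\widetilde Y\to Y$ has local sections, Theorem \ref{theorem:localization} allows us to assume that $Y$ is quasi-affine.

It suffices to prove that $Y^\circ=Y$, since then a composition of finitely many total sprays dominates everywhere.
Otherwise, let $y_0$ be the generic point of a component of $Y\setminus Y^\circ$.
Take $s:W\to Y$ over an affine neighborhood $U=\{q\neq0\}$ of $y_0$, with $q\in\cO(Y)$.
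Embed $Y$ as an open subset in an affine variety $\overline Y$.
By normality, $s$ extends to $U\times\bA^N\to\overline Y$.
For $l\gg0$, the map $s_0(y,\beta)=s(y,q^l\beta)$ extends to $Y\times\bA^N\to\overline Y$ and equals $y$ on $\{q=0\}$.
Then $W_0=s_0^{-1}(Y)$ is a partial spray of the kind fixed in Section \ref{section:sprays}.

Let $(O,\fm)$ be the local ring of $Y$ at $y_0$, with residue field $k$ and dimension $d$, and let $f\in Y(O)$ be the natural morphism.
For general $v\in\bC^N$, the line $tv$ lies in $W_0$ over $y_0$.
Call a based path in some $V*W_0$ \emph{good} if it reduces to $(0,tv)$ at the closed point.
We shall find a good path over $O$.
Spreading it out and rescaling $t$ as above gives a total spray whose differential at $y_0$ is a nonzero multiple of $ds_0(v)$.
These vectors span the fiber of the tangent bundle at $y_0$.
So a composition of such sprays dominates at $y_0$, a contradiction.
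If $d=0$, the line itself is a good path, so assume $d\ge1$.

\emph{Step 2: A good path over $\hat O$.}
Choose a subfield $k_0\subset O$ containing $\bC$ over which $k$ is finite, and regular parameters $y_1,\dots,y_d\in O$.
Then $\hat O=k[[y_1,\dots,y_d]]$ as a $k_0$-algebra, and $O$ is algebraic over $k_0[y_1,\dots,y_d]$.
Take $\phi_2,\dots,\phi_d\in y_1k[[y_1]]$ algebraically independent over $k(y_1)$.
Set $x_1=y_1$ and $x_i=y_i-\phi_i$ for $i\ge2$.
Then $O\to\hat O/(x_2,\dots,x_d)$ is injective.
By the choice of $y_0$, the punctured spectrum of $\hat O$ maps into $Y^\circ$.
Thus Proposition \ref{proposition:realizable} applies to each ring $\Lambda^{(j)}=\hat O/(x_{j+1},\dots,x_d)$ with $j\ge1$.

We construct a good path over $\Lambda^{(j)}$ by induction, starting with $tv$ for $j=0$.
Given one over $\Lambda^{(j-1)}$ in $W=V*W_0$, lift it to a polynomial vector $p_1$ over $\Lambda^{(j)}$ with $p_1(0)=0$.
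Set $p=p_1+x_jt^lv_1$, where $l>\deg p_1$ and $v_1$ is general.
By Lemma \ref{lemma:stable} (2), there is $\rho\in\cJ$ with
\[
\rho(f,p)=x_j^ie,\qquad x_j\nmid e.
\]
If $e$ is a unit, as is always the case for $j=1$, then $p$ is a good path.
Otherwise choose $w\in k^{j-1}\times\{0\}$ with $e(\tau w)\neq0$, and let $\Psi$ be the substitution $x\mapsto x+\tau w$.
Then $\Psi e$ is a unit times a distinguished polynomial $P$.
By \eqref{equation:rho} and Proposition \ref{proposition:realizable}, Lemma \ref{lemma:patching} applies to $g=\Psi f$ and $\gamma=\Psi p(t)$ over $\Lambda^{(j)}[1/x_j]$.
Let $\Phi$ be the result.

The set $\{P=0,\ (g,\gamma)\notin W\}$ is finite over $\Spec\Lambda^{(j)}[t]$.
It is disjoint from $\{t=0\}$.
It is also disjoint from $\{x_j=0\}$, because $\Psi x_j=x_j$ and $p$ is a path in $W$ modulo $x_j$.
So some $G\in1+x_jt\Lambda^{(j)}[t]$ vanishes on it.
For $n\gg0$, the vector $\Phi((1-G(t))^n,t)$ has coefficients in $\Lambda^{(j)}$, vanishes at $t=0$ and is congruent to $(0,p)$ modulo $x_j$.
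As in Lemma \ref{lemma:congruent}, it avoids the exceptional points of Lemma \ref{lemma:patching} (3).
It is therefore a good path.

\emph{Step 3: Descent to $O$.}
We now have a good path $\omega$ in some $W=V*W_0$ over $\hat O$.
Apply Proposition \ref{proposition:accessible} with $A=\hat O$ and $A'=\hat O[u_1,\dots,u_d]/(\sum u_iy_i-1)$.
We obtain a morphism $\Theta$ with values in some $V'*W$ and a polynomial vector $\xi(u,t)$ such that
\begin{equation}
\label{equation:artin}
(0,\omega(t))\equiv\Theta(f,\xi(u,t),t)\mod\textstyle\sum u_iy_i-1.
\end{equation}
The fact that $\omega$ is a path in $W$ is expressed by an identity $\sum a_i(t)h_i(\omega(t))=1$, where the $h_i\in O[\beta]$ define the complement of $W$.
This identity, \eqref{equation:artin} and $\omega(0)=0$ form a finite system of polynomial equations over $O$ in the coefficients of the polynomials involved.
By Artin's approximation theorem \cite[Theorem 1.10]{Artin}, it has a solution over the henselization of $O$ with the same reduction modulo $\fm$.
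So we may assume that $\omega$ and $\xi$ are defined over an \'etale neighborhood
\[
O'=O[\theta]_{(\fm,\theta)}/(F),\qquad F(0)\in\fm,\quad F'(0)\notin\fm.
\]

We use an observation of Lindel \cite{Lindel}.
After translating $\theta$ by an element of $\fm$, we may assume that $h=F(0)\neq0$.
Then $O/(h)=O'/(h)$, and so $O\to O'/(h^n)$ is surjective for all $n$.
Write $h=\sum c_iy_i$ and substitute $u_i=c_i/h$ in \eqref{equation:artin}.
This gives $(0,\omega)=\Theta(f,\xi_1(t)/h^l,t)$ with $\xi_1$ over $O'[t]$.
Choose $\xi_2$ over $O[t]$ with $\xi_2\equiv\xi_1\bmod h^n$, and set
\[
\tilde\omega(t)=\Theta(f,\xi_2(t)/h^l,t).
\]
For $n\gg0$, the coefficients of $\tilde\omega-(0,\omega)$ lie in $hO'$.
Hence those of $\tilde\omega$ lie in $O'\cap O[1/h]=O$.
The vector $\tilde\omega$ lies in $V'*W$ off $\{h=0\}$ by the definition of $\Theta$, and along $\{h=0\}$ because it agrees with $(0,\omega)$ there.
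It is the required good path over $O$.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}
\label{section:main}

We show that $Y$ is locally a retract of a variety to which the following lemma applies.

\begin{lemma}
\label{lemma:big}
Let $X$ be elliptic and $J\to X$ be a $\bG_a^l$-torsor.
Let $J'\subset J$ be an open subset which maps onto $X$ and whose complement has codimension at least two.
Then $J'$ is elliptic.
\end{lemma}

\begin{proof}
Let $s:U\times\bA^m\to X$ be the restriction of a dominating spray to a small affine open set $U$.
The torsor $s^*J$ is trivial, since its base is affine.
So $s$ lifts to a morphism $S:J|_U\times\bA^m\times\bA^l\to J$ satisfying condition (1) of Theorem \ref{theorem:removal}, where $\bA^l$ acts by translations.
The set $J\setminus J'$ has codimension at least one in every fiber over $X$, and at least two in the general fiber.
As every $s(x,\cdot)$ is dominant, $S^{-1}(J\setminus J')$ has codimension at least two in every fiber $\bA^m\times\bA^l$.
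Apply Theorem \ref{theorem:removal}.
\end{proof}

The approximation of numerators and denominators in Step 3 below follows Banecki \cite{Banecki}.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $\widetilde X\to X$ be the quasi-affine variety constructed in Step 1 of Section \ref{section:removal}.
By that section, it has a dominating total spray.
The projection $Y\times_X\widetilde X\to Y$ has local sections.
We may thus assume that $X$ is quasi-affine, with a dominating spray $s:X\times\bA^m\to X$.
Fix a closed point $y_0\in Y$ and an affine neighborhood $U$ of $y_0$, embedded in an affine space.

\emph{Step 1: A rational parametrization.}
By assumption, there are rational maps $(\pi,j):Y\dashrightarrow X\times\bA^l$ and $r_0:X\times\bA^l\dashrightarrow Y$ over $X$ whose composition is defined and equals $\id_Y$.
Write $j=j_0/q$ with $j_0\in\cO(U)^l$ and $0\neq q\in\cO(U)$.
Set $m'=m+l+1$ and
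\[
r_1:X\times\bA^{m'}\dashrightarrow Y,\qquad r_1(x,b,c,c_0)=r_0(s(x,b),c/c_0).
\]
Then $\pi\circ r_1$ extends to a morphism.
Since every $s(x,\cdot)$ is dominant, $r_1$ is defined at some point of every fiber $\{x\}\times\bA^{m'}$.

Let $M$ be a small neighborhood of $o=(\pi(y_0),0,y_0,0)$ in
\[
\{(x,b,y,z)\in X\times\bA^m\times U\times\bA^1:s(x,b)=\pi(y)\}.
\]
It is smooth over $X\times U\times\bA^1$.
Let $\psi=(\psi_i):M\to U$ be the projection, and set $\mu=(x,b,j_0(y),q(y)):M\to X\times\bA^{m'}$.
We can write the coordinates of $r_1$ in $U$ as $A_i/B$ with $A_i,B\in\cO(X\times\bA^{m'})$, in such a way that $B\circ\mu$ is the pullback of a nonzero function on $U$ and
\begin{equation}
\label{equation:fraction}
A_i\circ\mu=\psi_i\cdot(B\circ\mu).
\end{equation}
The function $\Delta=z\cdot(B\circ\mu)$ vanishes at $o$.
It does not vanish identically on the germ at $o$ of the fiber of $M\to X$.

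\emph{Step 2: Embedding the divisor $D=\{\Delta=0\}$.}
Let $N=\dim M-\dim X$.
Choose functions $w_1,\dots,w_{N-1}$ which are part of a coordinate system at $o$ on the fiber, and which cut out in it a smooth curve on which $\Delta$ has finite order $n\ge1$.
Then the scheme $D$ is quasi-finite over $X\times\bA^{N-1}$ at $o$.
Let $(R,\fm)$ be the local ring of $X\times\bA^{N-1}$ at the image of $o$.
By Zariski's main theorem, $\cO_{D,o}=C_\fn$ for a finite $R$-algebra $C$ and a maximal ideal $\fn$.
We have $C/\fm C=\bC[\varepsilon]/(\varepsilon^n)\times C'$, where the first factor corresponds to $\fn$.

Choose $\theta\in C$ with image $(\varepsilon,1)$.
Then $\fn$ is the only prime of $C$ over the maximal ideal $(\fm,\theta)$ of the subalgebra $R[\theta]$.
Nakayama's lemma gives $R[\theta]_{(\fm,\theta)}=\cO_{D,o}$.
It also shows that $\theta$ is a root of a monic polynomial $F$ over $R$ whose reduction defines $R[\theta]/\fm R[\theta]$, and hence has order $n$ at $0$.
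After multiplying $\theta$ by a unit of $R$, we may assume that the coefficients of $F$ lie in $\cO(X\times\bA^{N-1})$.

Lift $\theta$ to a function on $M$ which is a coordinate on the curve.
Then
\[
\iota=(x,w_1,\dots,w_{N-1},\theta):M\to X\times\bA^N
\]
is \'etale at $o$.
The function $F\circ\iota$ is a multiple of $\Delta$ with the same order on the curve, so it is a unit times $\Delta$.
We discard the monic irreducible factors of $F$ which do not vanish at $\iota(o)$.
The local ring at $\iota(o)$ maps onto $\cO_{D,o}$.
Hence there are regular functions $a=(a_1,\dots,a_{m'})$ and $\delta$ on $X\times\bA^N$ with $\delta(\iota(o))\neq0$ and
\begin{equation}
\label{equation:congruence}
\mu\equiv(x,(a/\delta)\circ\iota)\mod\Delta\quad\text{near }o.
\end{equation}
Every component of $\{F=0\}$ contains $\iota(o)$, so $\{F=\delta=0\}$ has codimension at least two.

\emph{Step 3: The retraction.}
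The variety
\[
J=\{(\zeta,u,u',v)\in(X\times\bA^N)\times\bA^2\times\bA^{m'}:uF(\zeta)+u'\delta(\zeta)=1\}
\]
is a $\bG_a^{m'+1}$-torsor over $(X\times\bA^N)\setminus\{F=\delta=0\}$.
Define
\[
\mu'=(x,u'a+Fv):J\to X\times\bA^{m'},\qquad r=r_1\circ\mu':J\dashrightarrow Y,
\]
and let $J'$ be the domain of definition of $r$.
Since $\pi$ is proper and $\pi\circ r$ extends to a morphism, $J\setminus J'$ has codimension at least two.
Since $F$ is monic, $\mu'$ is surjective, and therefore $J'$ maps onto $X$.
The image of $J'$ in $X\times\bA^N$ is thus an open subset which maps onto $X$ and whose complement has codimension at least two.
It is elliptic by Lemma \ref{lemma:big}.
A second application of that lemma shows that $J'$ is elliptic.

For $y$ near $y_0$, set $\sigma(y)=(\iota(\pi(y),0,y,0),0,1/\delta,0)\in J$.
Consider $J\times_{X\times\bA^N}M$ near the point $(\sigma(y_0),o)$, where it is \'etale over $J$.
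There $u'\equiv1/\delta\bmod F$, and so $\mu'\equiv\mu\bmod\Delta$ by \eqref{equation:congruence}.
Using \eqref{equation:fraction}, we get
\[
B\circ\mu'=(B\circ\mu)(1+zh),\qquad A_i\circ\mu'=(B\circ\mu)(\psi_i+zh_i)
\]
with regular functions $h$ and $h_i$.
Hence the pullback of $r$ is regular at this point and agrees with $\psi$ on $\{z=0\}$.
By faithful flatness, $r$ is regular at $\sigma(y_0)$, and $r\circ\sigma$ is the identity near $y_0$.
The inclusion of a neighborhood of $y_0$ in $Y$ therefore factors through the elliptic variety $J'$.
As $y_0$ was arbitrary, $Y$ is elliptic by Theorem \ref{theorem:localization}.
\end{proof}

\begin{remark}
The other half of Gromov's question, whether ellipticity descends from a blowup to its base, is not settled here.
Nor do we know whether removing a closed subset of codimension at least two always preserves ellipticity.
By Theorem \ref{theorem:removal}, it does so whenever there is a dominating spray which maps no divisor of any fiber into this subset.
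\end{remark}

\end{document}
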